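\documentclass[10pt]{amsart}
\usepackage[a4paper,hmargin=2.3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}[theo]{Hypothesis}
\newtheorem{rem}[theo]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A Mean-Field Bound on the Critical Temperature of Short-Range Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Ising spin glasses on an arbitrary graph, with independent symmetric couplings and an arbitrary variance profile. For Gaussian couplings we prove a finite-volume inequality which bounds the mean squared correlations by the Green function of the profile. It follows that, in every dimension, the Gaussian Edwards--Anderson model on $\Z^d$ has finite spin glass susceptibility and zero Edwards--Anderson order parameter at all temperatures above the mean-field value $\sqrt{2d}$. The same bound holds up to a factor $1+o(1)$ as $d\to\infty$ for every symmetric coupling law with unit variance and an exponential moment, including $\pm J$ couplings. The constant is sharp, in the sense that the susceptibility stays bounded as $d\to\infty$ only above this temperature.
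\end{abstract}

\maketitle

\section{Introduction}

Mean-field theory ignores fluctuations, so it is expected to overestimate the temperature at which a lattice system orders. For Ising ferromagnets this has been a theorem since the work of Griffiths \cite{Gri} and Fisher \cite{Fis}. In this paper we prove the corresponding statement for Ising spin glasses.

The main example is the Edwards--Anderson (EA) model \cite{EA} on $\Z^d$. Its Gibbs weight is $\exp(\beta\sum_{i\sim j}J_{ij}\sigma_i\sigma_j)$, where the $J_{ij}$ are independent and symmetric with unit variance. Its mean-field version, the Sherrington--Kirkpatrick (SK) model \cite{SK}, orders when the variances of the couplings at a site, measured in units of the temperature, add up to one. The mean-field bound is therefore the assertion that
\begin{equation}\label{eq:question}
\text{there is no spin glass order when } 2d\beta^2<1 .
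\end{equation}
Series expansions support \eqref{eq:question} and suggest that its constant is exact as $d\to\infty$ \cite{FH,SF}. To our knowledge it has not been proved in any dimension $d\ge3$, even up to a factor $1+o(1)$ for large $d$. The difficulty is that $\sum_j|\beta J_{ij}|$ is of order $\sqrt d$ near this temperature, so a proof has to use cancellations between the signs. Moreover, correlations are not monotone in the variances \cite{CUV}, and the ferromagnetic arguments do not apply.

Our use of a variance profile and its operator norm parallels the work of Guionnet, Ko, Krzakala and Zdeborov\'a \cite{GKKZ}, who studied matrix estimation with noise that varies from block to block. They attach an order parameter to each block and show that these parameters obey a linear inequality whose kernel is the profile of Fisher informations. The order parameters then vanish when the operator norm of the profile is small, and other noise laws behave like the Gaussian law with the same profile. Their blocks are macroscopic, and their inequality comes from a limiting fixed point equation. We show that an inequality of this kind holds with \emph{one block per site}, in finite volume, and without a planted signal.

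\subsection{Highlights of the main contributions}
Precise statements are in Section~\ref{sec:main}.
\begin{enumerate}
\item[(i)] We prove a \textbf{mean-field correlation inequality} for Gaussian couplings on any graph (Theorem~\ref{thm:gauss}). Its simplest case is
\[
\E\la\sigma_i\sigma_x\ra^2\le\sum_j \operatorname{Var}(\beta J_{ij})\,\E\la\sigma_j\sigma_x\ra^2,\qquad x\ne i .
\]
It implies \eqref{eq:question} for the Gaussian EA model in every dimension.

\item[(ii)] We prove \textbf{universality in the couplings}. Bounded couplings obey a similar inequality with an explicit correction (Theorem~\ref{thm:bounded}). For every symmetric law with an exponential moment, \eqref{eq:question} holds up to a factor $1+o(1)$ as $d\to\infty$ (Theorem~\ref{thm:EA}).

\item[(iii)] We identify the \textbf{exact threshold} for the susceptibility. For any profile $V$ whose rows are small in $\ell^2$, the susceptibility is asymptotic to $1/(1-\|V\|_{op})$ if $\|V\|_{op}<1$, and it diverges otherwise (Theorem~\ref{thm:threshold}).
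\end{enumerate}
We do not prove that the EA model has a phase transition in any fixed dimension. We also obtain independence of \emph{all} correlations from the boundary condition only above twice the mean-field temperature (Proposition~\ref{prop:bc}).

\subsection{Relation with previous work}

The classical high temperature results for the EA model rest on percolation arguments or on expansions controlled by the sizes $|\beta J_{ij}|$ \cite{BD,DKP,New97,DG}. They require $\beta$ to be of order $1/d$. The closest earlier work is that of Fr\"ohlich and Zegarli\'nski \cite{FZ}. They used sign cancellations to prove weak uniqueness and decay of correlations for square summable interactions, at sufficiently high temperature and without a sharp constant.

Sharp thresholds are known for mean-field models, starting with \cite{ALR} for the SK model, and on trees \cite{CCST}. For finitely many macroscopic species, see \cite{DW} for the high temperature region and \cite{CIM,BM} for the free energy at all temperatures. Hachem \cite{Hac} studies the free energy and the magnetizations for sparse variance profiles at high temperature. These are statements about a mean-field limit, and they do not exclude long-range order on a fixed lattice.

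On the Nishimori line the Gibbs measure is a posterior distribution. There, bounds of mean-field type follow from information percolation \cite{PW,AB}, and Okuyama and Ohzeki \cite{OO} derived one from correlation inequalities up to a factor $2$. These arguments use Bayes' rule, which is not available for symmetric couplings.

Our main observation is that the disorder measure, weighted by $Z^{-2}$, is even and more log-concave than the original Gaussian. We then apply the Brascamp--Lieb inequality \cite{BL} to an \emph{unnormalized} correlation. Log-concavity of negative powers of $Z$ has been used for free energies by Chen \cite{Chen}, and gauge symmetry has been used to locate the Hermite spectrum of EA correlations by Chatterjee \cite{Cha}. For bounded couplings we use the discrete Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. The iteration of our inequality follows the ferromagnetic pattern of \cite{Gri,Sim}, and \eqref{eq:wick} is an analogue of Newman's Gaussian inequality \cite{New75}. The lower bound uses path polynomials in the couplings, as in the expansion of \cite{ALR}. The proof of Proposition~\ref{prop:bc} is modelled on disagreement percolation \cite{vdBM}.

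\section{Main results}\label{sec:main}

\subsection{Setting}
Let $\Lambda$ be a finite set and let $K_{ij}=K_{ji}$ be couplings indexed by pairs of distinct sites. The inverse temperature is absorbed in the couplings. The following hypothesis is assumed throughout.

\begin{hyp}[Symmetric Couplings]
The $K_{ij}$ are independent, $K_{ij}$ has the same law as $-K_{ij}$, and $v_{ij}=\E K_{ij}^2<\infty$.
\end{hyp}

The matrix $V=(v_{ij})$, with $v_{ii}=0$, is the \emph{variance profile}. Let $\nu$ be a deterministic probability measure on $\{-1,1\}^\Lambda$, which encodes the boundary condition. A site $i$ is \emph{free} if $\nu$ is invariant under $\sigma_i\mapsto-\sigma_i$. Set
\[
H(\sigma)=\sum_{\{i,j\}}K_{ij}\sigma_i\sigma_j,\qquad Z=\int e^{H}\,d\nu,\qquad \la f\ra=\frac1Z\int fe^{H}\,d\nu .
\]
For $A,B\subset\Lambda$ write $\sigma_A=\prod_{i\in A}\sigma_i$ and $A^{ij}=A\triangle\{i,j\}$. Let $\la\,\cdot\mid B\ra$ be the conditional Gibbs expectation given the spins in $B$. The quantities we study are
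\begin{equation}\label{eq:defG}
G^B_A=\E\big\la\la\sigma_A\mid B\ra^2\big\ra,\qquad G_A=G_A^\emptyset=\E\la\sigma_A\ra^2,\qquad G(x,y)=\E\la\sigma_x\sigma_y\ra^2 .
\end{equation}
If $\sigma^1,\sigma^2$ are independent replicas and $\tau_i=\sigma^1_i\sigma^2_i$, then $G_A=\E\la\tau_A\ra$. We call $\|G\|_{op}$, the operator norm of the matrix $(G(x,y))$, the \emph{spin glass susceptibility}. In a translation invariant model it equals $\sum_xG(0,x)$.

We consider two classes of couplings. Each comes with a symmetric nonnegative matrix $W=(w_{ij})$.

\begin{hyp}[Gaussian Couplings]\label{hyp:gauss}
The $K_{ij}$ are Gaussian. In this case we set $W=V$.
\end{hyp}

\begin{hyp}[Bounded Couplings]\label{hyp:bounded}
There are constants $a_{ij}=a_{ji}$ with $|K_{ij}|\le a_{ij}$ such that, for $b_{ij}=\sinh(2a_{ij})$,
\[
\delta:=\max_{i,j}b_{ij}^2<1,\qquad \kappa:=\frac12\Big(\delta+\frac1{1-\delta}\max_i\sum_jb_{ij}^4\Big)<1 .
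\]
In this case we set $w_{ij}=\E\sinh^2(K_{ij})/(1-\kappa)$.
\end{hyp}

\subsection{The Mean-Field Inequality and Its Universality}

\begin{theo}[Mean-Field Inequality]\label{thm:gauss}
Assume Hypothesis~\ref{hyp:gauss}. If $i\in A\setminus B$ is free, then
\[
G^B_A\le\sum_jv_{ij}\,G^B_{A^{ij}} .
\]
\end{theo}

\begin{theo}[Universality of the Inequality]\label{thm:bounded}
Assume Hypothesis~\ref{hyp:bounded}. If $i\in A\setminus B$ is free, then
\[
G^B_A\le\sum_jw_{ij}\,G^{B,\setminus ij}_{A^{ij}},
\]
where the superscript $\setminus ij$ refers to the model with $K_{ij}$ set to zero.
\end{theo}

Iterating these inequalities shows that the overlap field $\tau$ is dominated by a Gaussian field.

\begin{cor}[Gaussian Domination]\label{cor:wick}
Assume Hypothesis~\ref{hyp:gauss} or~\ref{hyp:bounded}. Suppose that $\nu$ is uniform and $\|W\|_{op}<1$, and let $g=(I-W)^{-1}$. Then
\begin{equation}\label{eq:wick}
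G_A\le\sum_{\text{pairings $\pi$ of }A}\ \prod_{\{x,y\}\in\pi}g(x,y),\qquad \|G\|_{op}\le\frac1{1-\|W\|_{op}},
\end{equation}
and for every $u\in\R^\Lambda$,
\begin{equation}\label{eq:subgauss}
\E\Big\la\exp\sum_iu_i\tau_i\Big\ra\le\exp\frac{\|u\|_2^2}{2(1-\|W\|_{op})} .
\end{equation}
Under Hypothesis~\ref{hyp:gauss} we also have
\begin{equation}\label{eq:FE}
0\le\frac12\sum_{\{i,j\}}v_{ij}-\E\log Z\le-\frac14\log\det(I-V).
\end{equation}
\end{cor}

For the SK model with $\beta<1$, the right side of \eqref{eq:FE} tends to $-\frac14(\log(1-\beta^2)+\beta^2)$. This is the exact limit of the middle expression \cite{ALR}.

\subsection{The Threshold for the Susceptibility}
The bound on $\|G\|_{op}$ is asymptotically attained for every diffuse profile. No block structure or positive definiteness is needed.

\begin{theo}[Exact Threshold]\label{thm:threshold}
Consider a sequence of models with uniform $\nu$. Suppose that the couplings are Gaussian, or that $|K_{ij}|\le C_0\sqrt{v_{ij}}$ for a fixed $C_0$. If
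\[
\eta:=\max_i\Big(\sum_jv_{ij}^2\Big)^{1/2}\to0\qquad\text{and}\qquad\|V\|_{op}\to\lambda\in[0,\infty),
\]
then $\|G\|_{op}\to1/(1-\lambda)$ when $\lambda<1$, and $\|G\|_{op}\to\infty$ when $\lambda\ge1$.
\end{theo}

This covers the hypercube and every other sequence of regular graphs of diverging degree. It is the spin glass counterpart of the operator norm threshold in \cite{GKKZ}.

\subsection{Application to the Edwards--Anderson Model}
Let $K_{ij}=\beta J_{ij}$ on nearest neighbour edges, where the $J_{ij}$ are independent copies of a symmetric variable $J$ with $\E J^2=1$. Let $\chi_L=\sum_xG(0,x)$ on the torus of side $L\ge3$.

Let $\mu_L$ be the Gibbs measure in $[-L,L]^d$ with a free, periodic or deterministic fixed boundary condition. A \emph{limit state} is a subsequential limit in law $((J_{ij}),\mu)$ of the pairs $((J_{ij}),\mu_L)$. Almost surely, $\mu$ is a Gibbs state for its couplings. Its pure states are its conditional laws given the tail $\sigma$-field $\mathcal T$ of the spins, and the Edwards--Anderson order parameter is
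\[
q_{\mathrm{EA}}=\E\int\mu(\sigma_0\mid\mathcal T)^2\,d\mu .
\]
We say that the model is \emph{paramagnetic with rate} $\theta<1$ if the following two statements hold.
\begin{enumerate}
\item[(a)] On every torus, $G(0,x)\le\theta^{\dist(0,x)}$ and $\chi_L\le1/(1-\theta)$.
\item[(b)] In every limit state, $\mu(\sigma_A\mid\mathcal T)=0$ almost surely for all $A$ of odd size. Equivalently, almost every pure state is invariant under the global spin flip. In particular $q_{\mathrm{EA}}=0$.
\end{enumerate}

\begin{theo}[Mean-Field Bound for the EA Model]\label{thm:EA}\leavevmode
\begin{enumerate}
\item Let $J$ be Gaussian and $d\ge1$. If $2d\beta^2<1$, the model is paramagnetic with rate $2d\beta^2$.
\item Let $J=\pm1$, $\delta=\sinh^2(2\beta)$ and $\kappa=\frac\delta2\big(1+\frac{2d\delta}{1-\delta}\big)$. If $\delta<1$ and $2d\sinh^2\beta<1-\kappa$, the model is paramagnetic with rate $2d\sinh^2(\beta)/(1-\kappa)$.
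\item Suppose that $\E e^{c|J|}<\infty$ for some $c>0$. Let $0<b<1$ and $b^2<\theta<1$. For all large $d$ and all $\beta\le b/\sqrt{2d}$, the model is paramagnetic with rate $\theta$.
\item Under the same moment assumption, fix $b>0$ and set $\beta=b/\sqrt{2d}$. As $d\to\infty$, uniformly in $L$, we have $\chi_L\to1/(1-b^2)$ if $b<1$ and $\chi_L\to\infty$ if $b\ge1$.
\end{enumerate}
\end{theo}

Thus $T_c\le\sqrt{2d}$ for Gaussian couplings, and $T_c\le\sqrt{2d}\,(1+O(1/d))$ for $\pm J$ couplings. Part (2) already has content for $d=3$. It applies for $\beta\le0.26$, beyond the numerical critical point $0.2217$ of the ferromagnet.

For even observables we have the following weaker result. Let $U_r=[-r,r]^d\cap\Z^d$.

\begin{prop}[Dependence on the Boundary Condition]\label{prop:bc}
Let $J$ be Gaussian and $8d\beta^2<1$. Let $\la\cdot\ra_1,\la\cdot\ra_2$ be finite-volume states as above, with the same couplings, in boxes with $L_1,L_2>r$. For every $A\subset U_r$,
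\[
\E\big(\la\sigma_A\ra_1-\la\sigma_A\ra_2\big)^2\le4\,(8d\beta^2)^{\dist(A,U_r^c)} .
\]
In particular, there is only one limit state.
\end{prop}

\subsection{Outline of the Paper}
Section~\ref{sec:univ} proves Theorems~\ref{thm:gauss} and~\ref{thm:bounded}. The lower bound on the susceptibility is proved in Section~\ref{sec:lower}. The matching upper bound and Corollary~\ref{cor:wick} are proved in Section~\ref{sec:upper}. Section~\ref{sec:EA} treats the lattice model.

\section{The Mean-Field Inequality and Universality in the Couplings}\label{sec:univ}

For a configuration $\zeta$ on $B$ of positive $\nu$-probability, let
\[
Z_{A,\zeta}=\int\sigma_A\,\1\{\sigma|_B=\zeta\}\,e^H\,d\nu,\qquad Z_\zeta=Z_{\emptyset,\zeta},\qquad U_\zeta=(ZZ_\zeta)^{1/2}.
\]
Then $|Z_{A,\zeta}|\le U_\zeta$, and
\begin{equation}\label{eq:ratio}
G_A^B=\sum_\zeta\E\Big[\frac{Z_\zeta}{Z}\Big(\frac{Z_{A,\zeta}}{Z_\zeta}\Big)^2\Big]=\sum_\zeta\E\,\frac{Z_{A,\zeta}^2}{U_\zeta^2}.
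\end{equation}
Fix a free site $i\in A\setminus B$. We regard these quantities as functions of the vector $(K_{ij})_j$, with all other couplings frozen. They have three properties.
\begin{enumerate}
\item[(P1)] $Z$ and $Z_\zeta$ are even, and $Z_{A,\zeta}$ is odd. This follows from the change of variable $\sigma_i\mapsto-\sigma_i$.
\item[(P2)] $\log U_\zeta$ is convex, because $Z$ and $Z_\zeta$ are Laplace transforms of positive measures.
\item[(P3)] $\partial Z_{A,\zeta}/\partial K_{ij}=Z_{A^{ij},\zeta}$.
\end{enumerate}

\subsection{Gaussian Couplings}

\begin{lem}[Weighted Poincar\'e Inequality]\label{lem:BL}
Let $X_1,\dots,X_m$ be independent centered Gaussian variables with variances $v_j$. Let $U>0$ be smooth, even and log-convex, and let $F$ be smooth and odd with $|F|\le U$. Then
\[
\E\,\frac{F(X)^2}{U(X)^2}\le\sum_jv_j\,\E\,\frac{(\partial_jF(X))^2}{U(X)^2}.
\]
\end{lem}

\begin{proof}
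We may assume that all $v_j$ are positive. Since $U$ is even and log-convex, $U\ge U(0)>0$. Let $\pi$ be the probability measure proportional to $e^{-\phi(x)}dx$, where
\[
\phi(x)=\sum_j\frac{x_j^2}{2v_j}+2\log U(x).
\]
The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that
\[
\operatorname{Var}_\pi F\le\int\nabla F\cdot(\nabla^2\phi)^{-1}\nabla F\,d\pi
\]
when $\phi$ is smooth with positive definite Hessian and $F\in C^1\cap L^2(\pi)$. Here $\nabla^2\phi\succeq\operatorname{diag}(1/v_j)$. Also $\int F\,d\pi=0$, since $\pi$ is even and $F$ is odd. The claim follows on multiplying by $\E U^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
By (P1)--(P3), Lemma~\ref{lem:BL} applies to $F=Z_{A,\zeta}$ and $U=U_\zeta$, conditionally on the couplings not incident to $i$. It gives
\[
\E\,\frac{Z_{A,\zeta}^2}{U_\zeta^2}\le\sum_jv_{ij}\,\E\,\frac{Z_{A^{ij},\zeta}^2}{U_\zeta^2}.
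\]
Sum over $\zeta$ and use \eqref{eq:ratio}.
\end{proof}

\begin{rem}
The Poincar\'e inequality for the Gaussian measure itself, applied to $\la\sigma_A\ra$, would produce truncated correlations, and the resulting inequality would not close. Putting the denominator into the measure removes them.
\end{rem}

\subsection{Bounded Couplings}
We now need a version of Lemma~\ref{lem:BL} for random signs. For $\eps\in\{-1,1\}^m$, let $\eps^j$ be $\eps$ with coordinate $j$ flipped. For a function $F$, write $F^j(\eps)=F(\eps^j)$, $F^{jk}=(F^j)^k$ and $\nabla_jF=F^j-F$. Let $\E_\eps$ denote the uniform average.

\begin{lem}[Weighted Poincar\'e Inequality on the Cube]\label{lem:cube}
Let $a_1,\dots,a_m\ge0$ and $b_j=\sinh(2a_j)$. Suppose that $\delta=\max_jb_j^2<1$ and $\kappa=\frac12\big(\delta+\sum_jb_j^4/(1-\delta)\big)<1$. For $r=1,2$, let
\[
Z_r(\eps)=\int\exp\Big(\sum_ja_j\eps_js_j\Big)\,d\rho_r(s),
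\]
where $\rho_r$ is a nonzero finite positive measure on $\{-1,1\}^m$. If $U=(Z_1Z_2)^{1/2}$ is even and $F$ is odd, then
\[
\E_\eps\frac{F^2}{U^2}\le\frac1{4(1-\kappa)}\sum_j\E_\eps\frac{(\nabla_jF)^2}{UU^j}.
\]
\end{lem}

\begin{proof}
The operator $\mathcal Lf=\sum_j(U/U^j)\nabla_jf$ is self-adjoint for the inner product $(f,f')=\E_\eps[ff'/U^2]$. Its Dirichlet form is
\[
\mathcal E(f)=-(f,\mathcal Lf)=\frac12\sum_j\E_\eps\frac{(\nabla_jf)^2}{UU^j},
\]
and its kernel consists of the constants. We will show that for every $f$,
\begin{equation}\label{eq:bochner}
(\mathcal Lf,\mathcal Lf)\ge2(1-\kappa)\,\mathcal E(f).
\end{equation}
Applied to eigenfunctions, this shows that the nonzero eigenvalues of $-\mathcal L$ are at least $2(1-\kappa)$. Since $(F,1)=0$ by parity, the lemma follows.

\smallskip\noindent\textit{Step 1: The Bochner inequality.} Put $\xi_j=\nabla_jf/U^j$, so that $(\mathcal Lf,\mathcal Lf)=\E_\eps(\sum_j\xi_j)^2$. For $j\ne k$, the function
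\[
R_{jk}=\frac12\Big(\frac1{U^jU^k}+\frac1{UU^{jk}}\Big)
\]
is positive and does not depend on $\eps_j$ or $\eps_k$. The average of $\nabla_jf\,\nabla_kf$ over $\eps_j$ and $\eps_k$ equals $\frac14(\nabla_j\nabla_kf)^2$. Hence $\E_\eps[R_{jk}\nabla_jf\,\nabla_kf]\ge0$. Subtracting these terms gives
\begin{equation}\label{eq:step1}
(\mathcal Lf,\mathcal Lf)\ge\E_\eps\Big[\sum_j\xi_j^2+\frac12\sum_{j\ne k}\xi_j\xi_k\Big(1-\frac{U^jU^k}{UU^{jk}}\Big)\Big].
\end{equation}

\smallskip\noindent\textit{Step 2: The off-diagonal matrix is almost positive.} Fix $\eps$. Let $[\,\cdot\,]_r$ be the average under the probability measure proportional to $\exp(\sum_ja_j\eps_js_j)\,d\rho_r$. Let $Y_j=e^{-2a_j\eps_js_j}$ and
\[
x^{(r)}_{jk}=\frac{[Y_jY_k]_r}{[Y_j]_r[Y_k]_r}-1 .
\]
The matrix $x^{(r)}$ is a covariance matrix, so it is positive semidefinite. The identity $Y_j^2=2\cosh(2a_j)Y_j-1$ gives
\[
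1+x^{(r)}_{jj}=\frac{2\cosh(2a_j)}{[Y_j]_r}-\frac1{[Y_j]_r^2}\le\cosh^2(2a_j).
\]
Therefore $x^{(r)}_{jj}\le b_j^2$ and $|x^{(r)}_{jk}|\le b_jb_k\le\delta$.

For $j\ne k$ we have $Z_rZ_r^{jk}/(Z_r^jZ_r^k)=1+x^{(r)}_{jk}$. With $\bar x=\frac12(x^{(1)}+x^{(2)})$, it follows that
\[
1-\frac{U^jU^k}{UU^{jk}}=\bar x_{jk}-h_{jk},\qquad h_{jk}:=\bar x_{jk}-1+\prod_{r=1,2}\big(1+x^{(r)}_{jk}\big)^{-1/2}.
\]
By the inequality of arithmetic and geometric means, the product lies between $(1+\bar x_{jk})^{-1}$ and $\frac12\sum_r(1+x_{jk}^{(r)})^{-1}$. Thus
\[
0\le h_{jk}\le\frac12\sum_r\frac{(x^{(r)}_{jk})^2}{1+x^{(r)}_{jk}}\le\frac{b_j^2b_k^2}{1-\delta}.
\]
Using that $\bar x$ is positive semidefinite, and then the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:step2}
\sum_{j\ne k}\xi_j\xi_k(\bar x_{jk}-h_{jk})\ge-\delta\sum_j\xi_j^2-\frac{(\sum_jb_j^2|\xi_j|)^2}{1-\delta}\ge-2\kappa\sum_j\xi_j^2 .
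\end{equation}

\smallskip\noindent\textit{Step 3: Conclusion.} The function $(\nabla_jf)^2$ does not depend on $\eps_j$, so
\[
\E_\eps\xi_j^2=\E_\eps\Big[(\nabla_jf)^2\,\frac{U^{-2}+(U^j)^{-2}}2\Big]\ge\E_\eps\frac{(\nabla_jf)^2}{UU^j}.
\]
Together with \eqref{eq:step1} and \eqref{eq:step2}, this proves \eqref{eq:bochner}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Write $K_{ij}=|K_{ij}|\eps_j$ with independent uniform signs $\eps_j$, and condition on everything but these signs. By (P1), Lemma~\ref{lem:cube} applies with $a_j=|K_{ij}|$, $s_j=\sigma_i\sigma_j$, $Z_1=Z$, $Z_2=Z_\zeta$ and $F=Z_{A,\zeta}$. Its constant is at most the $\kappa$ of Hypothesis~\ref{hyp:bounded}.

Since $e^{Ks}=\cosh K+s\sinh K$ for $s=\pm1$, we have
\[
\nabla_jF=-2\sinh(K_{ij})\,Z^{\setminus ij}_{A^{ij},\zeta}.
\]
For the same reason, with $c=\la\sigma_i\sigma_j\ra^{\setminus ij}\in[-1,1]$,
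\[
Z(\eps)Z(\eps^j)=(Z^{\setminus ij})^2\big(\cosh^2K_{ij}-c^2\sinh^2K_{ij}\big)\ge(Z^{\setminus ij})^2 .
\]
The same bound holds for $Z_\zeta$, so $UU^j\ge(U_\zeta^{\setminus ij})^2$. The lemma gives
\begin{equation}\label{eq:conditional}
\E_\eps\frac{Z_{A,\zeta}^2}{U_\zeta^2}\le\frac1{1-\kappa}\sum_j\sinh^2(K_{ij})\,\E_\eps\frac{(Z^{\setminus ij}_{A^{ij},\zeta})^2}{(U^{\setminus ij}_\zeta)^2}.
\end{equation}
The last ratio does not involve $K_{ij}$. Take expectations and sum over $\zeta$.
\end{proof}

\section{Lower Bound --- Self-Avoiding Paths}\label{sec:lower}

\begin{prop}[Lower Bound on the Susceptibility]\label{prop:lower}
Consider a sequence of models with $\E|K_{ij}|^3\le C_0v_{ij}^{3/2}$, $\eta\to0$ and $\|V\|_{op}\to\lambda\in[0,\infty)$. Then
\[
\liminf\|G\|_{op}\ge\sum_{k\ge0}\lambda^k .
\]
\end{prop}

\begin{proof}
Since $G(x,x)=1$, the case $\lambda=0$ is trivial. Assume $\lambda>0$. We may pass to a subsequence that realizes the lower limit, and assume that $\|G\|_{op}\le M<\infty$ along it. Below, $C_k$ denotes a constant that depends only on $k$ and $C_0$.

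\smallskip\noindent\textit{Step 1: Bessel's inequality.} Consider a self-avoiding path $\gamma=(\gamma_0,\dots,\gamma_k)$ with edges $e_1,\dots,e_k$ of positive variance. Put
\[
K^\gamma=\prod_lK_{e_l},\qquad v^\gamma=\prod_lv_{e_l},\qquad c(\gamma)=\frac{\E[K^\gamma\la\sigma_{\gamma_0}\sigma_{\gamma_k}\ra]}{v^\gamma}.
\]
Distinct self-avoiding paths from $x$ to $y$ have distinct edge sets, so their variables $K^\gamma$ are orthogonal. Hence
\[
G(x,y)\ge\sum_{\gamma:x\to y}v^\gamma c(\gamma)^2 .
\]

Let $\ell=\|V\|_{op}$. By the Perron--Frobenius theorem there is a unit vector $f\ge0$ with $Vf=\ell f$. On the support of $f$, the kernel $p(i,j)=v_{ij}f_j/(\ell f_i)$ is stochastic, with stationary law $f_i^2$. Let $\mathbf E$ be the expectation for the stationary chain. A path of length $k$ has probability $f_{\gamma_0}f_{\gamma_k}v^\gamma/\ell^k$. Writing $\mathcal S_k$ for the event that it is self-avoiding, we get
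\begin{equation}\label{eq:bessel}
\|G\|_{op}\ge f^{\mathsf T}Gf\ge\sum_{k\ge0}\ell^k\,\mathbf E\big[c(\gamma_0,\dots,\gamma_k)^2\,\1_{\mathcal S_k}\big].
\end{equation}
The steps of the chain are diffuse on average:
\begin{equation}\label{eq:diffuse}
\mathbf E\,\|p(\gamma_0,\cdot)\|_2^2\le\ell^{-2}\sum_jf_j^2\sum_iv_{ij}^2\le\eta^2/\ell^2 .
\end{equation}
In particular, $\mathcal S_k$ fails with probability at most $k^2\eta/\ell$. It remains to show that $\mathbf E[|c-1|\1_{\mathcal S_k}]\to0$ for each fixed $k\ge1$.

\smallskip\noindent\textit{Step 2: The coefficient of a path.} Regard $\la\sigma_{\gamma_0}\sigma_{\gamma_k}\ra$ as a function of $K_{e_1},\dots,K_{e_k}$, and let $\Psi$ be its mixed derivative in these $k$ variables. Then $\Psi$ is the joint Gibbs cumulant of $\sigma_{\gamma_0}\sigma_{\gamma_k},\sigma_{e_1},\dots,\sigma_{e_k}$. Its own derivatives are higher cumulants, so they are bounded by $C_k$.

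By symmetry, only the part of $\la\sigma_{\gamma_0}\sigma_{\gamma_k}\ra$ that is odd in each $K_{e_l}$ contributes to $c(\gamma)$. This part equals $K^\gamma$ times the average of $\Psi(t_1K_{e_1},\dots,t_kK_{e_k})$ over $t\in[-1,1]^k$. The value $\Psi(0)$ is independent of the couplings on $\gamma$, and $v_{e_l}\le\eta$. Therefore
\[
|c(\gamma)-\E\Psi(0)|\le C_k\sum_l\frac{\E|K_{e_l}|^3}{v_{e_l}}\le C_k\sqrt\eta,\qquad|\E\Psi(0)-\E\Psi|\le C_k\sqrt\eta .
\]
Now expand the cumulant over partitions. The partition with one block contributes $\la\sigma_{\gamma_0}\sigma_{\gamma_k}\prod_l\sigma_{e_l}\ra=1$. Every other partition has a block that contains only edge variables. So
\begin{equation}\label{eq:coef}
|c(\gamma)-1|\le C_k\sqrt\eta+C_k\sum_{\emptyset\ne I\subset\{1,\dots,k\}}\Big(\E\Big\la\prod_{l\in I}\tau_{\gamma_{l-1}}\tau_{\gamma_l}\Big\ra\Big)^{1/2}.
\end{equation}

\smallskip\noindent\textit{Step 3: Averaging over the path.} The expectations in \eqref{eq:coef} are nonnegative for every path, so we may drop $\1_{\mathcal S_k}$ when bounding them. Let $m=\max I$. The product is $\tau_{\gamma_m}$ times a sign that depends on the path only through $\gamma_0,\dots,\gamma_{m-1}$. Averaging over $\gamma_m$ first, and then using the Cauchy--Schwarz inequality and \eqref{eq:diffuse}, we get
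\[
\mathbf E\,\E\Big\la\prod_{l\in I}\tau_{\gamma_{l-1}}\tau_{\gamma_l}\Big\ra\le\mathbf E\,\E\Big\la\Big|\sum_jp(\gamma_{m-1},j)\tau_j\Big|\Big\ra\le\big(M\,\mathbf E\|p(\gamma_0,\cdot)\|_2^2\big)^{1/2}\le\frac{\sqrt M\,\eta}\ell .
\]
This tends to zero. Hence the $k$th term of \eqref{eq:bessel} has lower limit at least $\lambda^k$, and Fatou's lemma concludes the proof.
\end{proof}

\section{The Upper Bound --- Random Walk Expansion}\label{sec:upper}

Let $\bar G^B_A$ be the maximum of $G_A^B$ over all models obtained by setting some of the couplings to zero. Each of these models satisfies the same hypothesis as the original one, with an entrywise smaller $W$. Theorems~\ref{thm:gauss} and~\ref{thm:bounded} therefore both give
\begin{equation}\label{eq:bar}
\bar G_A^B\le\sum_jw_{ij}\,\bar G^B_{A^{ij}}\qquad\text{for every free }i\in A\setminus B .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:wick}]
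Fix $i\in A$ and set $A'=A\setminus\{i\}$. Define
\[
\psi(y)=\bar G_{A'\triangle\{y\}},\qquad\psi_0(y)=\1\{y\in A'\}\,\psi(y).
\]
For $y\notin A'$, \eqref{eq:bar} reads $\psi(y)\le(W\psi)(y)$. Hence $\psi\le W\psi+\psi_0$ at every site. Since $W^n\to0$, iteration gives $\psi\le g\psi_0$. At $y=i$ this is
\[
\bar G_A\le\sum_{j\in A\setminus\{i\}}g(i,j)\,\bar G_{A\setminus\{i,j\}} .
\]
Induction on $|A|$ proves the first bound in \eqref{eq:wick}. Since also $g(x,x)\ge1$, we have $0\le G\le g$ entrywise, which gives the second.

Next, $\E\la\tau_{i_1}\cdots\tau_{i_m}\ra=G_A\ge0$, where $A$ is the set of sites that occur an odd number of times. Because $g\ge0$ and $g(x,x)\ge1$, the bound \eqref{eq:wick} and Wick's formula show that this is at most $\E[X_{i_1}\cdots X_{i_m}]$, for a centered Gaussian vector $X$ with covariance $g$. Expanding the exponential, the left side of \eqref{eq:subgauss} is at most $\E\exp\sum_i|u_i|X_i$. This proves \eqref{eq:subgauss}.

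Finally, let $Z_t$ and $G_t$ correspond to the Gaussian profile $tV$. Gaussian integration by parts gives
\[
\frac d{dt}\E\log Z_t=\frac12\sum_{\{i,j\}}v_{ij}\big(1-G_t(i,j)\big).
\]
By \eqref{eq:wick},
\[
0\le\sum_{\{i,j\}}v_{ij}G_t(i,j)\le\frac12\operatorname{Tr}\big(V(I-tV)^{-1}\big).
\]
Integrating over $t\in[0,1]$ gives \eqref{eq:FE}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
The lower bound is Proposition~\ref{prop:lower}. For Gaussian couplings the upper bound is \eqref{eq:wick}. For bounded couplings take $a_{ij}=C_0\sqrt{v_{ij}}$. Then $b_{ij}^2=O(v_{ij})$, $\kappa=O(\eta)$ and $w_{ij}\le(1+O(\eta))v_{ij}$. Thus $\limsup\|W\|_{op}\le\lambda$, and \eqref{eq:wick} applies again.
\end{proof}

\section{The Paramagnetic Phase of the Edwards--Anderson Model}\label{sec:EA}

In this section $\Lambda$ is a torus, or a box together with its frozen boundary sites, and $N(i)$ is the set of neighbours of $i$. To allow unbounded couplings, we use a version of \eqref{eq:bar} with an error term: for every free $i\in A\setminus B$,
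\begin{equation}\label{eq:star}
\bar G^B_A\le\frac{\theta_0}{2d}\sum_{j\in N(i)}\bar G^B_{A^{ij}}+\theta_1\max_{T\subset N(i),\ |T|\text{ odd}}\bar G^B_{(A\setminus\{i\})\triangle T}.
\end{equation}

\begin{lem}[Couplings with an Exponential Moment]\label{lem:exp}
Suppose that $\E e^{c|J|}<\infty$ and $\beta\le b/\sqrt{2d}$. Then \eqref{eq:star} holds with $\theta_0=b^2+o(1)$ and $\theta_1=o(1/d)$ as $d\to\infty$, uniformly in $\beta$, $\Lambda$, $A$ and $B$.
\end{lem}

\begin{proof}
The bounds below are unaffected by deleting edges, so it is enough to bound $G_A^B$. Let $\Omega$ be the event that $|K_{ij}|\le d^{-1/3}$ for all $j\in N(i)$. It does not depend on the signs. We split \eqref{eq:ratio} according to whether $\Omega$ occurs.

On $\Omega$, the inequality \eqref{eq:conditional} holds with $\kappa=O(d^{-1/3})$. In its $j$th term we bound $\1_\Omega$ by $\1\{|K_{ij}|\le d^{-1/3}\}$ and then integrate. This gives the first term of \eqref{eq:star}, with
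\[
\theta_0=\frac{2d}{1-\kappa}\,\E\big[\sinh^2(\beta J);\,|\beta J|\le d^{-1/3}\big]\le b^2+o(1).
\]

On $\Omega^c$ we use a crude estimate. Let the superscript $\setminus i$ refer to the model with all couplings at $i$ set to zero. Expand each factor $e^{K_{ij}\sigma_i\sigma_j}$ and average over $\sigma_i$. This gives
\[
Z_{A,\zeta}=\sum_{T\subset N(i),\ |T|\text{ odd}}\ \prod_{j\in T}\sinh K_{ij}\prod_{j\in N(i)\setminus T}\cosh K_{ij}\;Z^{\setminus i}_{(A\setminus\{i\})\triangle T,\,\zeta}.
\]
The terms are orthogonal with respect to the signs at $i$. Also $U_\zeta\ge U_\zeta^{\setminus i}$, by (P1) and (P2). The model $\setminus i$ is independent of the couplings at $i$, and $\sinh^2K+\cosh^2K=\cosh2K$. We thus obtain the second term of \eqref{eq:star}, with
\[
\theta_1=\E\Big[\1_{\Omega^c}\prod_{j\in N(i)}\cosh2K_{ij}\Big]\le\mathbb P(\Omega^c)^{1/2}\big(\E\cosh^2(2\beta J)\big)^{d}.
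\]
The last factor is bounded, because $\E\cosh^2(2\beta J)=1+O(1/d)$. Finally, $\mathbb P(\Omega^c)\le Cd\,e^{-c'd^{1/6}}$ for some constants $C,c'>0$.
\end{proof}

\begin{lem}[Criterion for the Paramagnetic Phase]\label{lem:criterion}
Suppose that \eqref{eq:star} holds on all tori and boxes, and that $\theta:=\theta_0+(2d+1)\theta_1<1$. Then the model is paramagnetic with rate $\theta$.
\end{lem}

\begin{proof}
\textit{Step 1: Exponential decay.} Work on a torus, with $B=\emptyset$, and fix a site $y$. Let $M_k$ be the maximum of $\bar G_{A\triangle\{y\}}$ over sets $A$ of odd size with $\dist(A,y)\ge k$. For $k\ge1$, apply \eqref{eq:star} at any $i\in A$. The sets $A^{ij}$ and $(A\setminus\{i\})\triangle T$ have odd size and lie at distance at least $k-1$ from $y$. Hence $M_k\le\theta M_{k-1}$, and $G(x,y)\le\theta^{\dist(x,y)}$.

\smallskip\noindent\textit{Step 2: The susceptibility.} Let $S$ be the simple random walk kernel on the torus. For $\theta'\in(\theta,1)$, set
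\[
u(x)=(I-\theta'S)^{-1}(x,y),\qquad u(A)=\sum_{x\in A}u(x).
\]
Then $u>0$, $u(y)\ge1$, and $Su=u/\theta'$ away from $y$. Let $M>0$ be the maximum of $\bar G_{A\triangle\{y\}}/u(A)$ over sets of odd size, and let $A$ attain it. If $y\notin A$, then \eqref{eq:star} at any $i\in A$ gives
\begin{align*}
Mu(A)&\le M\theta_0\big(u(A)-u(i)+Su(i)\big)+M\theta_1\big(u(A)+2d\,Su(i)\big)\\
&\le\frac\theta{\theta'}\,Mu(A),
\end{align*}
which is impossible. So $y\in A$, and therefore $M\le1$. Thus $G(x,y)\le u(x)$ and $\chi_L\le1/(1-\theta')$. Now let $\theta'$ decrease to $\theta$.

\smallskip\noindent\textit{Step 3: Pure states.} Take a box with $L>r$ and let $B=\Lambda\setminus U_r$. The argument of Step 1, with the distance to $B$ in place of the distance to $y$, gives
\[
G_A^B\le\theta^{\dist(A,U_r^c)}\qquad\text{for all $A\subset U_r$ of odd size.}
\]
By the Markov property, $\la\sigma_A\mid B\ra=m_r$, where $m_r$ is the mean of $\sigma_A$ in $U_r$ given the spins on its outer boundary. This is a bounded continuous function of finitely many couplings and spins, and it does not depend on $L$. The bound therefore passes to any limit state:
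\[
\E\int m_r^2\,d\mu\le\theta^{\dist(A,U_r^c)}.
\]
Since $\mu$ is a Gibbs state, $m_r$ is the conditional expectation of $\sigma_A$ given the spins outside $U_r$. By the reverse martingale theorem it converges to $\mu(\sigma_A\mid\mathcal T)$ as $r\to\infty$. This limit must vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EA}]
In cases (1) and (2), \eqref{eq:bar} gives \eqref{eq:star} with $\theta_1=0$ and with $\theta_0$ equal to the stated rate. In case (3) we use Lemma~\ref{lem:exp}. Lemma~\ref{lem:criterion} then proves all three statements.

For (4), the upper bound when $b<1$ follows from (3). On every torus we have $\|V\|_{op}=b^2$, $\eta=b^2/\sqrt{2d}$ and $\chi_L=\|G\|_{op}$. The lower bound is therefore Proposition~\ref{prop:lower}, applied along an arbitrary sequence of sides $L=L(d)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bc}]
Let $\la\cdot\ra$ be the product of the two states. Write $\sigma^1,\sigma^2$ for their spins and $Z_1,Z_2$ for their partition functions. Define $\tau_i=\sigma_i^1\sigma_i^2$ on $U_{r+1}$. For $A\subset U_{r+1}$, set
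\[
Q_A=\max_\varphi\ \E\la\sigma^1_A\,\varphi(\tau)\ra^2,
\]
where the maximum is over $\{0,1\}$-valued functions $\varphi$ that vanish when $\tau_A=1$. Then $Q_A\le1$ and $Q_\emptyset=0$. Since $\sigma_A^1-\sigma_A^2=2\sigma_A^1\1\{\tau_A=-1\}$, the left side of the proposition is at most $4Q_A$.

Let $i\in A\cap U_r$, and put $U=Z_1Z_2$ and $F=U\la\sigma^1_A\varphi(\tau)\ra$. Flipping both $\sigma_i^1$ and $\sigma_i^2$ preserves $\tau$. So, as functions of the couplings at $i$, $F$ is odd, while $U$ is even and log-convex. Moreover,
\[
\frac{\partial F}{\partial K_{ij}}=2U\big\la\sigma^1_{A^{ij}}\,\varphi(\tau)\1\{\tau_i=\tau_j\}\big\ra .
\]
The function $\varphi(\tau)\1\{\tau_i=\tau_j\}$ vanishes when $\tau_{A^{ij}}=1$. Lemma~\ref{lem:BL} therefore gives
\[
Q_A\le4\beta^2\sum_{j\in N(i)}Q_{A^{ij}}.
\]
Induction on $\dist(A,U_r^c)$, as in Step 1 above, gives $Q_A\le(8d\beta^2)^{\dist(A,U_r^c)}$. Letting $r\to\infty$ shows that every correlation converges in $L^2$ as $L\to\infty$, to a limit that does not depend on the boundary conditions.
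\end{proof}

\end{document}
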